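\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pro}{\mathbf P}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{On Colliot-Th\'el\`ene's question concerning sections over regular local rings: the case of cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a regular local ring whose residue field has at least $7$ elements, and let $K$ be its fraction field. We prove that a smooth cubic surface over $R$ with a $K$-point has an $R$-point. This is the analogue for cubic surfaces of Colliot-Th\'el\`ene's conjecture on quadrics. The characteristic is arbitrary and $R$ may be ramified.

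The result follows from a criterion which does not involve regularity. A smooth cubic surface over a connected noetherian semi-local ring with infinite residue fields has a section if and only if it carries a vector bundle whose second Chern number is prime to $3$. In particular, such a surface has a section once it has a point over a finite free algebra of rank prime to $3$.

Some applications are collected in the last section.
\end{abstract}

\section{Introduction}

By a \emph{smooth cubic surface} over a ring $R$ we mean a closed subscheme $X\subset\Pro^3_R$ which is defined by one cubic form $f$ and is smooth of relative dimension $2$ over $R$. If $R$ is local, an $R$-point of $X$ is a zero of $f$ having a unit among its coordinates. {\it All base rings in this paper are noetherian.}

Let $R$ be a regular local ring with fraction field $K$ and let $X$ be a smooth projective $R$-scheme. A question going back to Colliot-Th\'el\`ene \cite{CT1} asks for which $X$ one has
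\begin{equation}\label{Question}
X(K)\neq\emptyset\quad\Longrightarrow\quad X(R)\neq\emptyset .
\end{equation}
He conjectured this for quadrics. If $\dim R\ge2$, the given $K$-point need not extend, as the point $(s:t)$ of $\Pro^1$ over $k[s,t]_{(s,t)}$ shows. So another point has to be found. We answer the question for cubic surfaces.

\begin{thm}\label{Main}
Let $R$ be either a regular semi-local domain with infinite residue fields, or a regular local ring whose residue field has at least $7$ elements. Let $K$ be its fraction field and let $X$ be a smooth cubic surface over $R$. If $X_K$ has a rational point, or merely a closed point of degree prime to $3$, then $X(R)\ne\emptyset$.
\end{thm}

To state the criterion behind it we need one piece of notation. For a vector bundle $\mathcal E$ of rank $r$ on $X$ and a geometric point $s$ of $\Spec R$, the Riemann--Roch theorem gives
$$\deg c_2(\mathcal E_s)=\chi(\det\mathcal E_s)-\chi(\mathcal E_s)+r-1 .$$
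If $\Spec R$ is connected, this integer is therefore independent of $s$. We denote it by $c_2(\mathcal E)$.

\begin{thm}[Theorem A]\label{TheoremA}
Let $R$ be a semi-local ring with connected spectrum and infinite residue fields. For a smooth cubic surface $X$ over $R$ the following conditions are equivalent:
\begin{itemize}
\item[\rm(a)] $X(R)\neq\emptyset$;
\item[\rm(b)] $X(R')\neq\emptyset$ for a finite free $R$-algebra $R'$ of rank prime to $3$;
\item[\rm(c)] there is a vector bundle $\mathcal E$ on $X$ with $c_2(\mathcal E)$ prime to $3$;
\item[\rm(d)] every open subset of $X$ meeting all closed fibres has an $R$-point.
\end{itemize}
\end{thm}

A version for finite residue fields is Theorem \ref{TheoremB}.

For quadrics, (\ref{Question}) was proved by Panin \cite{Pa} in residue characteristic zero and by Panin and Pimenov \cite{PP} for rings containing a field of odd characteristic. For mixed characteristic see \cite{PG} and \cite{Tu}. For schemes of Borel subgroups, (\ref{Question}) follows from the Grothendieck--Serre conjecture \cite{Ce}, which is proved in \cite{Li} for all unramified regular local rings. These results concern homogeneous spaces. A cubic surface has moduli, has a finite automorphism group, and is in general not rational even when it has a rational point.

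Our plan is the one of \cite{Pa}: the $K$-point is first replaced by a finite \'etale multisection, and then a theorem of Springer type is applied (for quadrics, the one of \cite{PR}). We produce the multisection from a vector bundle, as Kleiman \cite{Kl} does for smoothing cycles. This is why ramification causes no difficulty.

For a field $R$, the implication (b)$\Rightarrow$(a) is the conjecture of Cassels and Swinnerton-Dyer for smooth cubic surfaces. Coray \cite{Co} reduced it to points of degree $4$ and $10$, see also \cite{CT2}. Voisin \cite{Vo} removed the degree $10$ in characteristic zero. Section \ref{SectLower} adapts their constructions. I also recall that the remaining degree $4$ has recently been treated over fields by Alexeev and Schreieder and by Koll\'ar. I have not been able to consult those texts, and the net of quadrics in Section \ref{SectFour} may well appear there. {\it No novelty is claimed for the case of a field.} Over a field one may specialize from a generic situation by the Lang--Nishimura lemma. Over a ring such a specialization is precisely what (\ref{Question}) asks for. So each step has to be built from linear choices, and has to be shown non-degenerate on every smooth cubic surface in every characteristic.

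One may expect Theorem \ref{Main} to hold for smooth cubic hypersurfaces of any dimension. We obtain this only under an extra hypothesis (Section \ref{SectExamples}). Residue fields with at most $5$ elements are also left open.

Here is the plan of the paper. Section \ref{SectEnough} contains general position lemmas. In Section \ref{SectChords} we move points by chords and tangents; its main result is Proposition \ref{Moving}. In Section \ref{SectLower} the degree of a point is lowered to four, and in Section \ref{SectFour} from four to one. Theorem A is proved in Section \ref{SectProofA} and extended to finite residue fields in Section \ref{SectFinite}. Theorem \ref{Main} is deduced in Section \ref{SectProofMain}. Examples are given in Section \ref{SectExamples}.

\section{Schemes with enough points}\label{SectEnough}

{\it In Sections \ref{SectEnough}--\ref{SectProofA}, $R$ and $X$ are as in Theorem A.} A \emph{geometric closed fibre} of an $R$-scheme is its base change to an algebraic closure of $R/\mathfrak m$, where $\mathfrak m$ is a maximal ideal.

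\begin{defn}
Let $W$ be a smooth $R$-scheme of finite type whose geometric closed fibres are irreducible. We say that $W$ has enough points if every open subset of $W$ meeting all closed fibres has an $R$-point.
\end{defn}

\begin{lem}\label{Enough}
The scheme $\Spec R$ has enough points. If $W$ has enough points, then so does $W'$ in each of the following cases:
\begin{itemize}
\item[\rm(1)] $W'$ is an open subset of $W$ meeting all closed fibres;
\item[\rm(2)] $W'$ is the total space of a vector bundle over $W$;
\item[\rm(3)] $W'$ is smooth of finite type and there is an $R$-morphism $W\to W'$ which is dominant on geometric closed fibres.
\end{itemize}
\end{lem}

\begin{proof}
Only (2) needs an argument. Let $U\subset W'$ be open and meet all closed fibres. Its image in $W$ is open, so it has an $R$-point $w$. The fibre of $W'$ over $w$ is given by a projective $R$-module $M$. For each maximal ideal $\mathfrak m$ some vector of $M/\mathfrak mM$ lies in $U$, because $R/\mathfrak m$ is infinite. Lift these vectors to one element of $M$. The resulting section maps all closed points of $\Spec R$ to $U$, hence factors through $U$.
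\end{proof}

Let $X^\circ\subset X$ be the complement of the union of the lines lying in the geometric fibres of $X$. It is open, since the scheme of lines is proper over $R$. Each geometric fibre of $X$ contains $27$ lines.

A section of a rank two bundle on a geometric fibre of $X$ will be called \emph{transversal} if its zero scheme is finite, reduced and contained in $X^\circ$. We say that a space of sections of a bundle \emph{generates $1$-jets} if it surjects onto the sections over the first infinitesimal neighbourhood of each point.

\begin{lem}\label{Transversal}
{\rm(1)} Let $T$ be an $R$-scheme of finite type and let $s$ be a section of a rank two bundle on $X_T$. The points of $T$ over which $s$ is transversal form an open subset. Over that subset the zero scheme of $s$ is finite \'etale.

{\rm(2)} On a geometric fibre of $X$, a general member of a space of sections generating $1$-jets of a rank two bundle is transversal.
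\end{lem}

\begin{proof}
The first assertion follows from the Jacobian criterion and the properness of $X$. For the second one, fix a point $x$. The condition $s(x)=0$ has codimension $2$. Together with $\det(ds_x)=0$ it has codimension $3$. The union of the lines has dimension $1$ and the surface has dimension $2$, whence the assertion.
\end{proof}

\section{Chords and tangents}\label{SectChords}

The constructions of this section are classical over a field, see \cite{Ma} and \cite{Ko1}.

Let $Z\subset X_T$ be a closed subscheme which is finite and flat of degree $2$ over $T$. It spans a relative line $\ell\subset\Pro^3_T$. Suppose that no fibre of $\ell$ lies in $X$. Then $\ell\cap X_T$ is a relative effective divisor of degree $3$ on $\ell$ containing $Z$. The difference is a $T$-point of $X$, the \emph{residual point} of $Z$. If $Z$ consists of two disjoint sections $y,y'$, we denote it by $y\circ y'$. Applied to tangent directions, this construction gives a morphism
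$$\tau:\Pro(T_{X^\circ/R})\to X .$$

Let $A$ be an $R$-algebra and let $e\in X^\circ(A)$. Let $B_1\subset\Pro(e^*T_{X/R})$ be the open subset $\tau^{-1}(X^\circ)$, and let $B=\Pro(\tau^*T_{X/R})$ be the resulting $\Pro^1$-bundle over $B_1$. Applying $\tau$ once more we get an $A$-morphism
\begin{equation}\label{Phi}
\varphi:B\to X_A .
\end{equation}

\begin{lem}\label{Tangent}
The morphism $\varphi$ is dominant on all geometric fibres.
\end{lem}

\begin{proof}
We work over an algebraically closed field. For $x\in X^\circ$ let $C_x$ be the section of $X$ by its tangent plane at $x$. It is a plane cubic which is singular at $x$ and contains no line through $x$. If it contained another line, the residual conic would be singular at $x$, and so would consist of lines through $x$. Thus $C_x$ is integral and $x$ is its only singular point. The image under $\tau$ of the tangent directions at $x$ is $C_x$. The set $C_x\cap X^\circ$ is infinite, and the curves $C_y$ with $y$ in this set are pairwise distinct. So their union is dense in $X$.
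\end{proof}

\begin{defn}
Let $S$ be the set of integers $n\ge1$ such that $X^\circ(R')\ne\emptyset$ for a finite \'etale $R$-algebra $R'$ of degree $n$. Let $X^{[n]}$ be the $R$-scheme of finite \'etale subschemes of $X$ of degree $n$.
\end{defn}

The set $S$ is closed under addition. It contains $3$, by Lemmas \ref{Enough} and \ref{Transversal} applied to the sections of $\cO_X(1)^{\oplus2}$. The scheme $X^{[n]}$ is the quotient of the complement of the diagonals in $X^n$ by the free action of the symmetric group. It is smooth, with irreducible geometric fibres.

\begin{prop}\label{Moving}
If $n\in S$, then $X^{[n]}$ has enough points.
\end{prop}

\begin{proof}
Take $e\in X^\circ(R')$ with $R'$ \'etale of degree $n$. In the construction of (\ref{Phi}) replace the two projective bundles by the corresponding vector bundles with their zero sections removed. We get a morphism $\tilde B\to X_{R'}$ which is dominant on geometric fibres. The Weil restriction $W=R_{R'/R}(\tilde B)$ is open in a vector bundle over an open subset of a vector bundle over $\Spec R$. Its geometric closed fibres are products of $n$ fibres of $\tilde B$, so they are non-empty. Hence $W$ has enough points.

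On geometric fibres, $W\to R_{R'/R}(X_{R'})$ is a product of $n$ dominant maps. The open subset of $R_{R'/R}(X_{R'})$ where the $n$ points are distinct maps onto $X^{[n]}$. It remains to apply Lemma \ref{Enough}.
\end{proof}

We also need the projection from an arbitrary point. If $x=(1:0:0:0)$ lies on $X$, write
\begin{equation}\label{Projection}
f=x_0^2f_1+x_0f_2+f_3,\qquad \delta=f_2^2-4f_1f_3,
\end{equation}
where $f_i$ is a form of degree $i$ in the other three variables.

\begin{lem}\label{Separable}
For a smooth cubic surface over any field one has $f_1\neq0$ and $\delta\neq0$. Thus the projection from $x$ is separable of degree $2$, and $t_x:y\mapsto x\circ y$ is a birational involution.
\end{lem}

\begin{proof}
Smoothness at $x$ gives $f_1\neq0$. Suppose that $\partial f/\partial x_0=2x_0f_1+f_2$ is zero. Then the characteristic is $2$. The other three partial derivatives have a common zero in $\Pro^3$, and by Euler's formula it is a singular point of $X$. So $\partial f/\partial x_0\neq0$. Now $(\partial f/\partial x_0)^2=\delta+4f_1f$ and $f$ is irreducible, whence $\delta\ne0$.
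\end{proof}

\begin{cor}\label{OnePoint}
If $X(R)\neq\emptyset$, then $X$ has enough points.
\end{cor}

\begin{proof}
Since $R$ is semi-local, we may take the given point to be $(1:0:0:0)$. Consider the vectors $v$ of the affine $3$-space such that $f_1(v)\delta(v)\neq0$ and both points $(s:v)$ with $s^2f_1(v)+sf_2(v)+f_3(v)=0$ lie in $X^\circ$. They form an open subset. It meets all closed fibres, by Lemma \ref{Separable} and because the $27$ lines project into a curve. So it has an $R$-point, and $2\in S$. By Proposition \ref{Moving} the scheme $X^{[2]}$ has enough points. The same argument shows that every point of a geometric closed fibre is residual to a pair of distinct points. We conclude by Lemma \ref{Enough}(1),(3).
\end{proof}

\section{Lowering the degree}\label{SectLower}

One has $\omega_{X/R}\cong\cO_X(-1)$ and $H^1(X,\cO_X(j))=0$ for all $j$. For $l\ge0$ the $R$-module $H^0(X,\cO_X(l))$ commutes with base change and is projective of rank
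$$N_l=\tfrac32\,l(l+1)+1 .$$
Thus $N_1=4$, $N_2=10$, and
\begin{equation}\label{Numbers}
N_l\equiv1\ (\mathrm{mod}\ 3),\qquad N_{l+1}-N_l=3(l+1),\qquad N_l+N_{l+1}=3(l+1)^2+2 .
\end{equation}
The first Lemma is a form of Coray's residuation \cite{Co}.

\begin{lem}\label{Link}
Let $l\geq1$. If $n\in S$ and $n\le N_l-2$, then $3l^2-n\in S$.
\end{lem}

\begin{proof}
Let $U\subset X^{[n]}$ be the open set of those $Z$ which impose independent conditions on $H^0(\cO_X(l))$. The triples $(Z,s,s')$ with $Z\in U$ and $s,s'\in H^0(I_Z(l))$ form a vector bundle $W$ over $U$. Let $W^\circ\subset W$ be the open subset where the section $(s,s')$ of $\cO_X(l)^{\oplus2}$ is transversal.

We check that each geometric closed fibre of $W^\circ$ is non-empty. Take a transversal pair $(s,s')$, with zero scheme $\Gamma$. The Koszul complex gives $h^0(I_\Gamma(l))=2$. So $\Gamma$ imposes $N_l-2$ conditions, and it has a subset $Z$ of $n$ points imposing independent conditions. Then $(Z,s,s')\in W^\circ$.

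By Proposition \ref{Moving} and Lemma \ref{Enough} the scheme $W^\circ$ has an $R$-point. It gives finite \'etale $R$-schemes $Z\subset\Gamma\subset X^\circ$ of degrees $n$ and $3l^2$. The complement $\Gamma\setminus Z$ is finite \'etale of degree $3l^2-n>0$.
\end{proof}

The second Lemma uses Voisin's idea \cite{Vo} of changing the section of a rank two bundle.

\begin{lem}\label{Bundle}
Let $l\ge2$. If $N_l+1\in S$, then $N_l-2\in S$.
\end{lem}

\begin{proof}
Set $n=N_l+1$. Consider the following open conditions on a set $Z$ of $n$ points in a geometric fibre of $X^\circ$:
\begin{itemize}
\item[(i)] no non-zero section of $\cO_X(l)$ vanishes at $N_l$ points of $Z$;
\item[(ii)] the scheme of length $n+6$, obtained from $Z$ by replacing any three of its points with their first infinitesimal neighbourhoods, imposes independent conditions on $H^0(\cO_X(l+1))$.
\end{itemize}
A general $Z$ satisfies (i). It also satisfies (ii). Indeed, three non-collinear points may be taken as coordinate points. Since $l\ge2$, the monomials $x_i^lx_j$ show that their first neighbourhoods impose independent conditions. Further general points impose new conditions as long as a non-zero section is left, and $n+6\le N_{l+1}$ by (\ref{Numbers}).

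By Proposition \ref{Moving} we can choose $Z\in X^{[n]}(R)$ which lies in $X^\circ$ and satisfies (i) and (ii) on all geometric closed fibres.

We perform Serre's construction over $R$ (for a field see \cite[Thm.~5.1.1]{HL}). The sheaf $\mathcal L=\mathcal Ext^1(I_Z(l+1),\cO_X)$ is invertible on $Z$. There is an exact sequence
$$0\to \mathrm{Ext}^1(I_Z(l+1),\cO_X)\to H^0(Z,\mathcal L)\xrightarrow{\ d\ }H^2(X,\cO_X(-l-1)).$$
Here $d$ is a map of projective $R$-modules of ranks $N_l+1$ and $N_l$, and it commutes with base change. On a geometric closed fibre it is Serre dual to the restriction of sections of $\cO_X(l)$ to $Z$. By (i) it is surjective there, and a generator of its kernel vanishes at no point of $Z$. Hence $d$ is surjective, its kernel is free of rank one, and a generator of the kernel generates $\mathcal L$. In the corresponding extension
$$0\to\cO_X\xrightarrow{\ s\ }\mathcal E\to I_Z(l+1)\to0$$
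the sheaf $\mathcal E$ is therefore locally free, and $Z$ is the zero scheme of $s$. In particular $c_2(\mathcal E)=n$. By (ii) the group $H^1(\mathcal E)$ vanishes on closed fibres. So $H^0(X,\mathcal E)$ is projective and commutes with base change.

Let $U\subset X^{[3]}$ be the open set of those $D$ for which $H^0(\mathcal E)\to H^0(\mathcal E|_D)$ is surjective. The pairs $(D,s')$ with $D\in U$ and $s'|_D=0$ form a vector bundle $W$ over $U$. Let $W^\circ\subset W$ be the open subset where $s'$ is transversal.

On a geometric closed fibre take for $D$ three points of $Z$. Then
$$\mathcal E|_D=(I_Z/I_Z^2)(l+1)|_D ,$$
and $H^0(\mathcal E)$ surjects onto $H^0(I_Z(l+1))$. So (ii) shows that $D\in U$, and thus $(D,s)\in W^\circ$.

Since $3\in S$, it follows that $W^\circ$ has an $R$-point $(D,s')$. The zero scheme of $s'$ is finite \'etale of degree $n$, lies in $X^\circ$ and contains $D$. Removing $D$ we get $n-3\in S$.
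\end{proof}

\begin{cor}\label{Four}
If $S$ contains an integer prime to $3$, then $4\in S$.
\end{cor}

\begin{proof}
Let $n$ be the least such integer. If $n\le2$, then $4$ is a multiple of $n$. Otherwise choose $l\ge1$ with $N_l\le n<N_{l+1}$. Then $n\le N_{l+1}-2$, because $3$ divides $N_{l+1}-1$.

Suppose that $n\equiv2\pmod 3$. Adding a multiple of $3$ we get $N_{l+1}-2\in S$. Lemma \ref{Link} and (\ref{Numbers}) give $N_l\in S$, which contradicts the choice of $n$.

So $n\equiv1\pmod3$. Then $N_{l+1}-3\in S$, and Lemma \ref{Link} gives $N_l+1\in S$. By Lemma \ref{Bundle} and the choice of $n$ we must have $l=1$. Thus $5\in S$, hence $8\in S$. Lemma \ref{Link} now gives $12-8\in S$.
\end{proof}

\section{Points of degree four}\label{SectFour}

\begin{prop}\label{FourToOne}
If $4\in S$, then $X(R)\ne\emptyset$.
\end{prop}

We will thicken the four points inside $X$ to a scheme of length $8$ cut out by three quadrics $Q_1,Q_2,Q_3$. It is a non-reduced form of the classical Cayley octad. Then $f=\sum l_mQ_m$ with linear forms $l_m$, and their common zero is a point of $X$.

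Set $V=R^4$. Let $p_1,\dots,p_4$ be non-coplanar points of $X$ over an $R$-algebra. Locally they are represented by a basis $e_1,\dots,e_4$, with dual basis $x_1,\dots,x_4$. Set
$$a_{ij}=df_{e_i}(e_j)\qquad(i\neq j).$$
Over a field, $a_{ij}=0$ means that $p_j$ lies in the tangent plane at $p_i$. Let $U\subset X^{[4]}$ be the open set of non-coplanar quadruples in $X^\circ$ such that for all distinct $i,j,k$
\begin{equation}\label{General}
a_{ij}\ne0,\qquad a_{ij}a_{jk}a_{ki}\neq a_{ji}a_{kj}a_{ik}.
\end{equation}
These conditions do not depend on the order or on the scaling of the $e_i$.

\begin{lem}\label{UNonEmpty}
The open set $U$ meets all closed fibres.
\end{lem}

\begin{proof}
Work on a geometric closed fibre. As $X^4$ is irreducible, it suffices to satisfy each inequality separately. Let $x\in X^\circ$ and let $y\ne x$ be a point of $C_x$. Then $x$ is not in the tangent plane at $y$. Otherwise the line joining $x$ and $y$ would meet $X$ with multiplicity at least $4$, and would lie in $X$.

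Take $p_1\in X^\circ$ and $p_2\in C_{p_1}\cap X^\circ$ with $p_2\neq p_1$. Then $a_{12}=0$ and $a_{21}\neq0$. For a general $p_3$ we have $a_{13}\ne0$. We also have $a_{32}\neq0$, by the above remark applied to $x=p_2$. So $a_{12}a_{23}a_{31}=0\neq a_{21}a_{32}a_{13}$.
\end{proof}

Write a bivector as $q=\sum_{i<j}q_{ij}\,e_i\wedge e_j$, and set $q_{ji}=-q_{ij}$, $q_{ii}=0$. Set $v_i=\sum_jq_{ij}e_j$. Consider the four linear equations
\begin{equation}\label{Linear}
df_{e_i}(v_i)=\sum_{j\neq i}a_{ij}q_{ij}=0\qquad(i=1,\dots,4)
\end{equation}
and the quartic
$$\Phi(q)=q_{13}q_{24}q_{14}q_{23}-q_{12}q_{34}q_{14}q_{23}+q_{12}q_{34}q_{13}q_{24}.$$

\begin{lem}\label{Pencil}
At a geometric point of $U$ the solutions of {\rm(\ref{Linear})} form a space $P$ of dimension $2$. For distinct $i,j,k$ the functions $q_{ij},q_{ik}$ are coordinates on $P$. The quartic $\Phi$ does not vanish identically on $P$.
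\end{lem}

\begin{proof}
Clearly $\dim P\geq2$. Let $q\in P$ satisfy $q_{12}=q_{13}=0$. The first equation gives $q_{14}=0$. The other three form a system in $q_{23},q_{24},q_{34}$ with determinant $a_{23}a_{34}a_{42}-a_{32}a_{43}a_{24}\neq0$. So $q=0$. By symmetry this proves the first two assertions.

Now take $0\ne q\in P$ with $q_{12}=0$. Then $q_{13},q_{14},q_{23},q_{24}$ are all non-zero, and $\Phi(q)$ is their product.
\end{proof}

The solutions of (\ref{Linear}) do not depend on the order or on the scaling of the $e_i$. So they form a rank two subbundle of the trivial bundle $\Lambda^2V$ on $U$. Let $W$ be the open subset of its total space where $\Phi(q)\prod_{i<j}q_{ij}\neq0$. This condition is independent of the choices too. By Lemmas \ref{UNonEmpty} and \ref{Pencil}, $W$ meets all closed fibres.

Over $W$ the four tangent vectors $e_i+\varepsilon v_i$ (with $\varepsilon^2=0$) define a closed subscheme $Y\subset\Pro^3_W$, finite and flat of degree $8$. By (\ref{Linear}) it lies in $X_W$. Let $\mathcal N\subset \mathrm{Sym}^2V^*\otimes\cO_W$ be the sheaf of quadrics vanishing on $Y$.

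\begin{lem}\label{Net}
The sheaf $\mathcal N$ is a subbundle of rank $3$. Multiplication identifies $V^*\otimes\mathcal N$ with the sheaf of cubic forms vanishing on $Y$.
\end{lem}

\begin{proof}
The assertions are \'etale local on $W$, so we may use the basis $e_i$. Set $r_{ij}=1/q_{ij}$ and
$$Q_{ijk}=r_{ij}x_ix_j+r_{jk}x_jx_k+r_{ki}x_kx_i .$$
A quadric vanishes on $Y$ if and only if it has the form $\sum_{i<j}c_{ij}x_ix_j$ with $\sum_jc_{ij}q_{ij}=0$ for each $i$, where $c_{ji}=c_{ij}$. Hence all $Q_{ijk}$ lie in $\mathcal N$. Subtracting a combination of $Q_{124},Q_{134},Q_{234}$ from an element of $\mathcal N$, we can make $c_{12}=c_{13}=c_{23}=0$. The equations then give $c_{14}=c_{24}=c_{34}=0$. So these three quadrics form a basis of $\mathcal N$, and $\mathcal N$ is a subbundle.

We claim that at a geometric point of $W$ the only common zeros of $\mathcal N$ are the points $p_i$. Let $x$ be a common zero. If $x_k=0$ for some $k$, the equations $Q_{ijk}(x)=0$ give $x_ix_j=0$ for all $i\neq j$. So $x$ is one of the $p_i$. If no coordinate vanishes, set $y_i=1/x_i$. The equations become
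$$r_{ij}y_k+r_{jk}y_i+r_{ki}y_j=0 .$$
They say that $r\wedge y=0$ for the bivector $r=(r_{ij})$. Then $r$ is decomposable, so its Pfaffian vanishes. But
$$r_{12}r_{34}-r_{13}r_{24}+r_{14}r_{23}=\Phi(q)\Big/\prod_{i<j}q_{ij}\neq0 .$$
This proves the claim.

Thus at each geometric point a basis of $\mathcal N$ is a regular sequence, and it has no linear syzygies. So $V^*\otimes\mathcal N$ embeds in $\mathrm{Sym}^3V^*\otimes\cO_W$ as a subbundle of rank $12$. On the other hand, the monomials $x_i^3$ and $x_i^2x_j$ show that the restriction of cubic forms to $Y$ is surjective. Its kernel is therefore a subbundle of rank $20-8=12$. It contains the first subbundle, so the two coincide.
\end{proof}

Since $Y\subset X_W$, the form $f$ defines a section of $V^*\otimes\mathcal N$, that is, a homomorphism
$$\lambda:V\otimes\cO_W\to\mathcal N .$$
In a local basis of $\mathcal N$ we have $f=l_1Q_1+l_2Q_2+l_3Q_3$ and $\lambda=(l_1,l_2,l_3)$. Let $W^\circ\subset W$ be the open subset where $\lambda$ is surjective.

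\begin{lem}\label{Independent}
The open set $W^\circ$ meets all closed fibres.
\end{lem}

\begin{proof}
Work on a geometric closed fibre. For each line $L\subset X$ fix equations $u_1=u_2=0$ and a decomposition $f=u_1A_1+u_2A_2$. Then
$$\sigma_L=-A_1/u_2=A_2/u_1$$
is a regular section of $\cO_X(1)$ over $X\setminus L$. It is not the restriction of a linear form $m$. Otherwise the quadrics $A_1+mu_2$ and $A_2-mu_1$ would vanish on $X$, so they would be zero, and so would $f$.

For $(p_1,\dots,p_4)$ in $U$ let $m_L$ be the unique linear form which agrees with $\sigma_L$ at these four points. We first choose the points so that
\begin{equation}\label{Differential}
\text{for every $L$, the differential of $m_L-\sigma_L$ on $X$ is non-zero at $p_1$.}
\end{equation}
Fix $p_1,p_2$ belonging to some quadruple in $U$. Since $a_{12}\neq0$, there is a unique linear form $m'_L$ which agrees with $\sigma_L$ to first order at $p_1$ and agrees with it at $p_2$. Complete $p_1,p_2$ to a quadruple in $U$ such that no $m'_L-\sigma_L$ vanishes at $p_3$. Then $m_L\neq m'_L$ for every $L$, which gives (\ref{Differential}).

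By Lemma \ref{Pencil} the map $q\mapsto v_1$ is an isomorphism from $P$ onto the tangent space of $X$ at $p_1$. So for a general $q\in P$ we get a point of $W$ at which no $m_L-\sigma_L$ vanishes on $Y$.

Suppose that $\lambda$ is not surjective at this point. Then $f=l_1Q_1+l_2Q_2$ with $Q_1,Q_2\in\mathcal N$. The forms $l_1,l_2$ are independent, because $f$ is irreducible. They define a line $L\subset X$, and after a linear change we may assume $l_i=u_i$. Then $Q_1=A_1+mu_2$ and $Q_2=A_2-mu_1$ for a linear form $m$. On $X\setminus L$ this reads
$$Q_1=u_2(m-\sigma_L),\qquad Q_2=-u_1(m-\sigma_L).$$
Hence $m-\sigma_L$ vanishes on $Y$. In particular $m=m_L$, and we have a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{FourToOne}]
By Proposition \ref{Moving} and Lemmas \ref{Enough} and \ref{Independent} the scheme $W^\circ$ has an $R$-point. At this point the kernel of $\lambda$ is a rank one direct summand of $V$. The form $f=\sum l_mQ_m$ vanishes on it.
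\end{proof}

\section{Proof of Theorem A}\label{SectProofA}

We begin with a computation which is used again in Section \ref{SectProofMain}.

\begin{lem}\label{Syzygy}
On a smooth cubic surface over an algebraically closed field let
$$0\to\mathcal E\to\mathcal L_{m}\to\dots\to\mathcal L_0\to\mathcal T\to0$$
be an exact sequence, where $\mathcal T$ has finite length $n$ and each $\mathcal L_i$ is a direct sum of sheaves $\cO(3j)$. Then $\deg c_2(\mathcal E)\equiv\pm n\pmod3$.
\end{lem}

\begin{proof}
Compute total Chern classes in the Chow ring modulo numerical equivalence and modulo $3$. We have $c(\mathcal L_i)=1$ and $c(\mathcal T)=1-n[\mathrm{pt}]$. The Whitney formula gives $c(\mathcal E)=c(\mathcal T)^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Corollary \ref{OnePoint} gives (a)$\Rightarrow$(d), and (d)$\Rightarrow$(b) is clear.

(b)$\Rightarrow$(c). Let $\mathcal T$ be the direct image of the structure sheaf under the given morphism $\Spec R'\to X$. It is coherent and flat over $R$. Choose an exact sequence
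$$0\to\mathcal E\to\mathcal L_1\to\mathcal L_0\to\mathcal T\to0$$
in which the $\mathcal L_i$ are sums of sheaves $\cO_X(3j)$. Then $\mathcal E$ is flat over $R$ and the sequence stays exact on fibres. The fibres are smooth surfaces, so $\mathcal E$ is locally free on them, and hence on $X$. Now apply Lemma \ref{Syzygy}.

(c)$\Rightarrow$(a). Twisting by $\cO_X(3j)$ does not change $c_2(\mathcal E)$ modulo $3$. So we may assume that $M=H^0(X,\mathcal E)$ is projective, commutes with base change, and generates the $1$-jets of $\mathcal E$ on all geometric closed fibres. The rank of $\mathcal E$ is at least $2$, since $c_2(\mathcal E)\ne0$.

Suppose that the rank is at least $3$. On a geometric closed fibre a general element of $M$ vanishes nowhere, and this is an open condition. By Lemma \ref{Enough} some $s\in M$ vanishes nowhere on $X$. The quotient $\mathcal E/s\cO_X$ is a vector bundle with the same $c_2$, and $M$ still generates its $1$-jets. Repeating this with the same $M$, we reach a bundle of rank $2$.

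By Lemmas \ref{Enough} and \ref{Transversal} this bundle has a section whose zero scheme lies in $X^\circ$ and is finite \'etale of degree $c_2(\mathcal E)$. So $S$ contains an integer prime to $3$. Corollary \ref{Four} gives $4\in S$, and Proposition \ref{FourToOne} gives $X(R)\neq\emptyset$.
\end{proof}

\section{An extension to finite residue fields}\label{SectFinite}

\begin{thm}[Theorem B]\label{TheoremB}
Let $R$ be a local ring whose residue field $k$ is finite and has at least $7$ elements. Let $X$ be a smooth cubic surface over $R$ carrying a vector bundle $\mathcal E$ with $c_2(\mathcal E)$ prime to $3$. Then $X(R)\neq\emptyset$.
\end{thm}

We descend along a tower of quadratic extensions, a method used for cubics by Swinnerton-Dyer \cite{SD} and Koll\'ar \cite{Ko2}. Choose local rings
$$R=R_0\subset R_1\subset R_2\subset\cdots,$$
each finite \'etale of degree $2$ over the previous one. Let $k_i$ be the residue field of $R_i$. The construction of residual points and Lemmas \ref{Tangent} and \ref{Separable} did not use any hypothesis on residue fields.

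\begin{lem}\label{Lift}
There are an index $j$ and a dense open subset $U\subset X_{k_j}$ such that for all large $i$ every point of $U(k_i)$ lifts to $X(R_i)$.
\end{lem}

\begin{proof}
The union of the $R_i$ is a local ring with infinite residue field. It is noetherian by \cite[$0_{\rm III}$, 10.3.1.3]{EGA}. Theorem A applies to it, so $X^\circ(R_j)\neq\emptyset$ for some $j$. Let $\varphi:B\to X_{R_j}$ be the corresponding morphism (\ref{Phi}). The scheme $B$ is a projective bundle over an open subset of $\Pro^1_{R_j}$. So $B(R_i)\to B(k_i)$ is surjective for $i\geq j$. The formula
$$\psi(b,b')=\varphi(b)\circ\varphi(b')$$
defines a morphism $\psi$ from an open subset of $B\times B$ to $X_{R_j}$.

\begin{clm}\label{Irreducible}
Over $\bar k$, the geometric generic fibre of $\psi$ is irreducible.
\end{clm}

Assume the Claim. Then the fibres of $\psi$ over a dense open subset $U\subset X_{k_j}$ are geometrically irreducible. By the Lang--Weil estimate, for large $i$ the fibre over every point of $U(k_i)$ has a $k_i$-point. Lift it to $(B\times B)(R_i)$ and apply $\psi$. This gives the Lemma.

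To prove the Claim, let $\Omega$ be an algebraic closure of $\bar k(X)$ and let $x\in X(\Omega)$ be the generic point. The map $(y,y')\mapsto(y,y\circ y')$ is a birational involution of $X\times X$. So the components of the fibre over $x$ correspond to the prime ideals of
$$\Omega(B)\otimes_{\Omega(X)}t_x^*\,\Omega(B).$$
Let $N$ be the Galois closure of the separable part of the finite extension $\Omega(B)/\Omega(X)$. It suffices to prove that $N\cap t_x^*N=\Omega(X)$.

The extension $N$ is \'etale over a dense open subset $U_0$ defined over $\bar k$. Let $D$ be a curve in the complement of $U_0$, and pick $y\in D(\bar k)$. The map $t_x$ is defined at $y$, since $x$ lies on no line of $X$. The point $t_x(y)=t_y(x)$ is generic over $\bar k$, so it lies in $U_0$. Hence $t_x^*N$ is unramified at the generic point of $D$. Thus $N\cap t_x^*N$ is unramified in codimension one on $X_\Omega$. By purity of the branch locus it comes from a finite \'etale cover. This cover is trivial, because $X_\Omega$ is a smooth projective rational surface.
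\end{proof}

Say that $y'\in X(k_{i+1})$ \emph{lies above} $y\in X(k_i)$ if $y'$ is not $k_i$-rational, the line joining $y'$ to its conjugate is not contained in $X$, and $y$ is the residual point of this pair. In that case, if $y'$ lifts to $X(R_{i+1})$, then $y$ lifts to $X(R_i)$. Indeed, the lift is a closed immersion $\Spec R_{i+1}\to X_{R_i}$, and we take its residual point.

We use Weil's bound $\bigl|\,\#X(\mathbf F_Q)-Q^2-1\,\bigr|\le7Q$, see \cite{Ma}. We also use that a plane curve of degree $d\le Q$ has at most $d(Q+1)$ points over $\mathbf F_Q$.

\begin{lem}\label{Count}
Let $Q=\#k_i$ and $y\in X(k_i)$. At least $(Q^2-10Q-3)/2$ of the $k_i$-rational lines through $y$ contain a point lying above $y$.
\end{lem}

\begin{proof}
Use the notation (\ref{Projection}) at $y$. For $v\in\Pro^2(k_i)$ consider the binary form $s^2f_1(v)+stf_2(v)+t^2f_3(v)$. The total number of rational zeros of these forms is $\#X(k_i)+Q\le Q^2+8Q+1$.

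Let $d$ be the number of $v$ with $\delta(v)=0$. Each of them contributes at least one zero, and $d\le4(Q+1)$ by Lemma \ref{Separable}. Among the other $v$, let $a$ contribute two zeros and let $b$ contribute none. Then
$$a+b+d=Q^2+Q+1,\qquad 2a+d\le Q^2+8Q+1 .$$
Hence $2b\ge Q^2-6Q+1-d\ge Q^2-10Q-3$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $q=\#k$. The number of points of $X(k_1)\setminus X(k_0)$ lying on no $k$-rational line of $X$ is at least
$$(q^4-7q^2)-(q^2+7q)-27(q^2-q)=q^4-35q^2+20q .$$
This is positive for $q\geq7$. So some $y_1\in X(k_1)$ lies above a point $y_0\in X(k_0)$. Since $\#k_1\geq49$, Lemma \ref{Count} extends this to a sequence of points $y_i\in X(k_i)$, each lying above the previous one.

Let $U$ be as in Lemma \ref{Lift}. Its complement is contained in a curve. The projection of that curve from $y_i$ lies in a plane curve whose degree is bounded independently of $i$. So only $O(\#k_i)$ rational lines through $y_i$ meet the complement of $U$ outside $y_i$. By Lemma \ref{Count}, for large $i$ we can choose $y_{i+1}\in U(k_{i+1})$. This point lifts to $X(R_{i+1})$. Then $y_i,y_{i-1},\dots,y_0$ lift in turn, and $X(R)\neq\emptyset$.
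\end{proof}

\section{Proof of Theorem \ref{Main}}\label{SectProofMain}

\begin{proof}
Let $z$ be a closed point of $X_K$ of degree $n$ prime to $3$, and let $Z\subset X$ be its closure. The scheme $Z$ may be neither finite nor flat over $R$. However, $X$ is regular of finite dimension, since it is smooth over $R$. Hence there is an exact sequence
$$0\to\mathcal E\to\mathcal L_m\to\dots\to\mathcal L_0\to\cO_Z\to0$$
in which the $\mathcal L_i$ are sums of sheaves $\cO_X(3j)$ and $\mathcal E$ is locally free. {\it This is the only use of the regularity of $R$.}

The sequence stays exact on the geometric generic fibre, where $\cO_Z$ becomes a sheaf of length $n$. By Lemma \ref{Syzygy} the integer $c_2(\mathcal E)$ is prime to $3$. If the residue fields of $R$ are infinite, Theorem A gives $X(R)\neq\emptyset$. In the remaining case Theorem B gives the same conclusion.
\end{proof}

\section{Examples}\label{SectExamples}

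In (1) and (2), $R$ is a regular semi-local domain with infinite residue fields and $K$ is its fraction field.

\begin{itemize}
\item[(1)] Suppose that $3\in R^\times$. Let $g$ be a ternary cubic form defining a smooth curve over $R$, and let $u\in R^\times$. {\it If $g$ represents $u$ over $K$, then it represents $u$ over $R$.} Indeed, the surface $g(x,y,z)=uw^3$ is smooth. By Theorem \ref{Main} and Theorem A(d) it has an $R$-point at which $w$ is invertible.

\item[(2)] Let $Y\subset\Pro^n_R$ be a smooth cubic hypersurface, $n\geq3$. {\it If $Y_K$ contains a subvariety of codimension $2$ and of degree prime to $3$, then $Y(R)\neq\emptyset$.} By Bertini's theorem and Lemma \ref{Enough} there is a linear subspace $\Pro^3_R$ cutting out a smooth cubic surface $X\subset Y$. Intersection with the subvariety gives a zero-cycle of degree prime to $3$ on $X_K$, and Theorem \ref{Main} applies. This covers cubic threefolds containing a line or a conic over $K$. It also covers cubic fourfolds containing a plane, a quartic scroll or a quintic del Pezzo surface over $K$.

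\item[(3)] Let $T$ be a smooth variety over a field with at least $7$ elements, and let $X\to T$ be a smooth family of cubic surfaces. If it has a rational section, then it has a section over a Zariski neighbourhood of each point of $T$.

\item[(4)] Regularity cannot be weakened to normality in Theorem \ref{Main}. The form $f=x^3+2y^3+7z^3+14w^3$ has no non-trivial zero over $\mathbf Q_7$. Let $R$ be the local ring of the affine cone $f=0$ at its vertex. It is a normal domain. The constant surface $f=0$ over $R$ has a tautological point over the fraction field. It has no $R$-point, since it has no point over the residue field.
\end{itemize}

\end{document}
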